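\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Prime values of cubic polynomials in six variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
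We prove that an irreducible cubic polynomial with integer coefficients and no fixed prime divisor takes infinitely many prime values, provided that it depends essentially on at least six variables. Neither homogeneity nor non-singularity is assumed. This improves a theorem of Pleasants from 1966, which requires ten variables. If the cubic part is non-singular, or is not a cone and contains no rational line, we also obtain the Bateman--Horn asymptotic formula. In the non-singular case Destagnol and Sofos had proved this formula for nine or more variables.
\end{abstract}

\maketitle

\section{Introduction}

Bunyakovsky's conjecture, in its form for several variables, predicts that an irreducible integer polynomial takes infinitely many prime values unless a congruence or a sign condition prevents it. In degree one this is Dirichlet's theorem. In degree two it was proved by Iwaniec \cite{Iw} for all polynomials which depend essentially on two variables, and it is open in one variable.

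Much less is known in degree three. Heath-Brown \cite{HB1} showed that $x^3+2y^3$ represents infinitely many primes, and Heath-Brown and Moroz \cite{HBM} extended this to irreducible binary cubic forms. These arguments depend on a factorization over a number field, which is usually destroyed by adding terms of lower degree.

To discuss arbitrary cubic polynomials, call $P\in\bZ[x_1,\dots,x_n]$ \emph{non-degenerate} if there is no non-zero $h\in\bQ^n$ for which $h\cdot\nabla P$ vanishes identically. This says that no linear substitution reduces the number of variables. In 1966 Pleasants \cite{Pl1,Pl2} proved the conjecture for non-degenerate cubic polynomials with $n\geq 10$. He used the circle method when the cubic part of $P$ does not vanish on a large rational subspace, and restricted $P$ to translates of the subspace when it does.

One may also ask for an asymptotic formula. Let $\nu_P(p)$ be the proportion of $x\in(\bZ/p\bZ)^n$ with $P(x)\equiv0 \pmod p$, and put
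\[\fS(P)=\prod_p\frac{1-\nu_P(p)}{1-1/p}.\]
For a cubic polynomial and a box $\fB\subset\bR^n$, the Bateman--Horn heuristic predicts that
\begin{equation}\label{BH}
\#\{x\in\bZ^n\cap B\fB:\ |P(x)|\text{ is prime}\}\sim\fS(P)\vol(\fB)\frac{B^n}{3\log B}
\end{equation}
as $B\to\infty$. Destagnol and Sofos \cite{DS} proved formulae of this kind in every degree. For cubic polynomials with non-singular cubic part their theorem needs $n\geq9$.

In this paper we lower both thresholds to six. Our first result is:

\begin{theorem}\label{MT1}
Let $P\in\bZ[x_1,\dots,x_n]$ be a non-degenerate cubic polynomial which is irreducible over $\bQ$ and has no fixed prime divisor. If $n\geq6$, then $P$ represents infinitely many positive primes.
\end{theorem}

Write $C$ for the homogeneous cubic part of $P$. We say that $C$ is a \emph{cone} if it is degenerate, and that it \emph{contains a rational line} if it vanishes on a two-dimensional subspace of $\bQ^n$. The main case of Theorem \ref{MT1} follows from an asymptotic formula:

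\begin{theorem}\label{MT2}
Let $n\geq6$, and let $P\in\bZ[x_1,\dots,x_n]$ be a cubic polynomial which is irreducible over $\bQ$ and has no fixed prime divisor. Suppose either that $C$ is non-singular, or that $C$ is not a cone and contains no rational line. Then \eqref{BH} holds for every box $\fB$ of positive volume.
\end{theorem}

The second alternative puts no restriction on the complex singular locus. It holds, for instance, whenever $C$ has no non-trivial rational zero. For the polynomials covered by Theorem \ref{MT1} but not by Theorem \ref{MT2} we obtain no asymptotic formula, and our method does not settle the conjecture for five or fewer variables.

\subsection{Sketch of the proofs of Theorems \ref{MT1} and \ref{MT2}}

Let $S(\alpha)$ be the exponential sum of $P$ over a box of side $B$. By the Cauchy--Schwarz inequality, it is enough to show that the mean square of $S$ over the minor arcs is a little smaller than $B^{2n-3}$.

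We start from the averaged van der Corput differencing which Heath-Brown \cite{HB2} introduced for cubic forms in 14 variables, and which Browning \cite{Br} applied to forms that split. This replaces $S$ by the sums of the quadratic polynomials $P(x+h)-P(x)$ with $|h|\ll H$. For $n=6$ the pointwise bounds for these sums give exactly $B^{2n-3}$. The critical range consists of the arcs around fractions $a/q$ with $q\leq B^{6/5}$, where $H=q^{1/3}$.

We gain a power of $B$ in this range from two observations. For $q$ well below $B^{6/5}$, the pointwise bound is sharp only when $q$ has a large common factor with a certain minor of the Hessian at $h$, and few $q$ do. For $q$ near $B^{6/5}$ with no such common factor, it is sharp for few numerators $a$. Both statements are proved by elementary counting, which is why singular forms cause no difficulty. A different way of combining differencing with an average over $a$, through a Kloosterman refinement, was used by Marmon and Vishe \cite{MV} for quartic forms.

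The argument requires Davenport's bound for the number of $h$ at which the Hessian has small rank. Davenport \cite[Chapter 14]{Da} proved this bound for forms with no rational zero. We take his argument one step further and show that the bound can fail only if $C$ is a cone or contains a rational line. A cone with no rational line is handled by a weaker mean square estimate in five variables. When there is a rational line we restrict $P$ to parallel planes, following Pleasants, and apply Iwaniec's theorem.

\subsection{Organization of the paper}

In Section \ref{crit} we reduce the counting of primes to a mean square estimate, state that estimate as Proposition \ref{main}, and deduce Theorem \ref{MT2}. Section \ref{alg} contains the algebraic input. Theorem \ref{MT1} is proved in Section \ref{degen}. Section \ref{prelim} sets up the differencing and the bounds for quadratic sums, and Sections \ref{large} and \ref{small} prove Proposition \ref{main}.

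\subsection*{Notation}

We write $e(t)=e^{2\pi it}$, $|x|$ for the maximum norm, and $\|x\|$ for the distance in this norm to the nearest integer vector. A star on a sum over $a$ restricts it to reduced residues modulo $q$. The Hessian matrix of $C$ at $h$ is
\[M(h)=\big(\partial_i\partial_jC(h)\big)_{i,j}.\]
It is linear in $h$. The trilinear form $\tau(h,y,z)=y^{t}M(h)z$ is symmetric, and $\tau(x,x,x)=6C(x)$. The form $C$ is a cone if and only if $M(h)=0$ for some non-zero rational $h$. Implied constants may depend on the polynomial, on the weight function, and on any fixed exponents.

\section{Counting primes by means of a mean square}\label{crit}

We shall use the circle method for three different polynomials, so we begin with a general criterion. Let $F\in\bZ[x_1,\dots,x_m]$ be absolutely irreducible. Fix $\beta_1,\dots,\beta_m>0$, and put $B_i=X^{\beta_i}$ and $V=B_1\cdots B_m$. Suppose that
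\[\phi_X(u)=X^{-1}F(B_1u_1,\dots,B_mu_m)\]
tends coefficientwise to a polynomial $\phi(u)$ as $X\to\infty$. For a smooth function $w$ with compact support in $\{\phi>0\}$, put
\[S(\alpha)=\sum_{x\in\bZ^m}w\Big(\frac{x_1}{B_1},\dots,\frac{x_m}{B_m}\Big)e(\alpha F(x)).\]
Given $A>0$, let $L=(\log X)^A$. Let $\fM\subset\bR/\bZ$ be the set of $a/q+\theta$ with $q\leq L$, $(a,q)=1$ and $|\theta|\leq L/X$, and let $\fm$ be its complement.

\begin{lemma}\label{criterion}
Suppose that for some $A>0$ we have
\begin{equation}\label{minor}
\int_{\fm}|S(\alpha)|^2\,d\alpha\ll\frac{V^2}{X(\log X)^2}.
\end{equation}
Then
\[\sum_{F(x)\text{ prime}}w\Big(\frac{x_1}{B_1},\dots,\frac{x_m}{B_m}\Big)\log F(x)=\Big(\fS(F)\int w+o(1)\Big)V.\]
The product $\fS(F)$ converges absolutely, and is positive if $F$ has no fixed prime divisor.
\end{lemma}

\begin{proof}
Choose $K>1+\sup\phi$, the supremum being over the support of $w$, and let $U(\alpha)=\sum_{p\leq KX}e(\alpha p)\log p$. The sum in question is $\int_0^1S\overline U$. Since $\int_0^1|U|^2\ll X\log X$, the minor arcs contribute $o(V)$.

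On $\fM$, the Siegel--Walfisz theorem and a splitting into residue classes give
\begin{align*}
U(a/q+\theta)&=\frac{\mu(q)}{\varphi(q)}\int_0^{KX}e(\theta t)\,dt+O(XL^{-10}),\\
S(a/q+\theta)&=V\gamma(a,q)\int w(u)e(\theta X\phi_X(u))\,du+O(VL^{-10}),
\end{align*}
where $\gamma(a,q)=q^{-m}\sum_{b\bmod q}e(aF(b)/q)$. The measure of $\fM$ is $O(L^3/X)$, so the error terms contribute $o(V)$. For $u$ in the support of $w$, the number $\phi_X(u)$ stays in a compact subset of $(0,K)$. Hence
\[\int_{|\theta|\leq L/X}\int_0^{KX}e\big(\theta(X\phi_X(u)-t)\big)\,dt\,d\theta=1+O(1/L).\]
It remains to evaluate $\sum_{q\leq L}\mu(q)\varphi(q)^{-1}\sum_a^*\gamma(a,q)$. The inner sum is multiplicative in $q$. At a prime it equals $p\nu_F(p)-1$, which is $O(p^{-1/2})$ by the Lang--Weil estimate. The series therefore converges absolutely to
\[\prod_p\Big(1-\frac{p\nu_F(p)-1}{p-1}\Big)=\fS(F).\]
A factor vanishes only if $\nu_F(p)=1$.
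\end{proof}

Now let $P$ be a cubic polynomial in $n$ variables. We say that its cubic part $C$ satisfies \emph{Davenport's condition} if
\begin{equation}\label{Dav}
\#\{h\in\bZ^n:\ |h|\leq H,\ \rank M(h)=r\}\ll H^r\qquad(H\geq1,\ 0\leq r\leq n).
\end{equation}
This implies that $M(h)\neq0$ for all non-zero $h\in\bZ^n$, and that $\det M$ is not the zero polynomial.

We call a smooth function $w\geq0$ \emph{admissible} if it is not identically zero and is supported in a closed ball of the following kind. The centre $\xi$ satisfies $C(\xi)\det M(\xi)\neq0$. Throughout the ball, $C$ and one fixed partial derivative $\partial_iC$ are non-zero, and the operator norm of $M(\xi)^{-1}M(u)-I$ is at most $1/2$. By Euler's identity, every small enough ball around such a point $\xi$ has these properties.

Put $X=B^3$ and
\begin{equation}\label{Sdef}
S(\alpha)=\sum_{x\in\bZ^n}w(x/B)e(\alpha P(x)).
\end{equation}
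For $R,\Theta\geq1$ let $\fa(R,\Theta)$ be the set of $a/q+\theta\in\bR/\bZ$ with
\[R\leq q<2R,\qquad(a,q)=1,\qquad\Theta\leq1+X|\theta|<2\Theta,\]
and define
\[J(R,\Theta)=\frac{X}{B^{2n}}\int_{\fa(R,\Theta)}|S(\alpha)|^2\,d\alpha.\]
By Dirichlet's theorem, every $\alpha$ has an approximation with $q\leq B^{6/5}$ and $|\theta|\leq q^{-1}B^{-6/5}$. Thus $\fm$ is covered by the sets $\fa(R,\Theta)$ for which $R$ and $\Theta$ are powers of two, $R\Theta>L/4$, and
\begin{equation}\label{range}
R\leq B^{6/5},\qquad R\Theta\leq2B^{9/5}.
\end{equation}

\begin{proposition}[Main mean square estimate]\label{main}
Suppose that $C$ satisfies \eqref{Dav} and that $w$ is admissible. Then, uniformly in the range \eqref{range},
\[J(R,\Theta)\ll(R\Theta)^{1/2}\quad\text{if }n\geq5,\qquad J(R,\Theta)\ll(R\Theta)^{-\delta}\quad\text{if }n\geq6,\]
where $\delta>0$ depends only on $n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{MT2}]
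Proposition \ref{geom} below shows that $C$ satisfies \eqref{Dav}. The polynomial $P$ is absolutely irreducible. Otherwise it would be a constant times a product of three conjugate linear polynomials, and $M(h)$ would always have rank at most $3$.

Let $w$ be admissible. Summing Proposition \ref{main} over powers of two gives
\[\int_\fm|S|^2\ll B^{2n}X^{-1}L^{-\delta/2},\]
which implies \eqref{minor} for large $A$. Apply Lemma \ref{criterion} to $P$ or $-P$, according to the sign of $C$ on the support of $w$. Since $\log|P(x)|=3\log B+O(1)$ there, we obtain
\begin{equation}\label{weighted}
\sum_{|P(x)|\text{ prime}}w(x/B)\sim\fS(P)\frac{B^n}{3\log B}\int w.
\end{equation}

Given $\ep>0$, cover the boundary of $\fB$ and the zeros of $C\det M$ in $\fB$ by finitely many open cubes of total volume less than $\ep$. As $\nu_P(p)=1/p+O(p^{-3/2})$, an upper bound sieve shows that for large $B$ the dilates of these cubes contain $O(\ep B^n/\log B)$ points at which $|P|$ is prime. By compactness there are finitely many admissible functions, supported in $\fB$, whose sum is at most $1$ and equals $1$ on the uncovered part of $\fB$. Applying \eqref{weighted} to each of them and letting $\ep\to0$ proves \eqref{BH}.
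\end{proof}

\section{Algebraic criteria for Davenport's condition}\label{alg}

The non-singular case of the next proposition is well known; see Hooley \cite{Ho}. In the other case, the argument as far as \eqref{tangent} is Davenport's.

\begin{proposition}\label{geom}
Let $C$ be a rational cubic form. If $C$ is non-singular, or if $C$ is not a cone and contains no rational line, then \eqref{Dav} holds.
\end{proposition}

\begin{proof}
Let $Z$ be the set of $h\in\bQ^n$ with $\rank M(h)=r$, and let $\cV$ be an irreducible component of its Zariski closure in $\bC^n$. Then $Z\cap\cV$ is dense in $\cV$, so $\cV$ is defined over $\bQ$. A variety of dimension $d$ has $O(H^d)$ integer points with $|h|\leq H$. It therefore suffices to prove that $\dim\cV\leq r$.

Suppose that $C$ is non-singular. The affine cone $\{(h,y)\in\bC^{2n}:M(h)y=0\}$ meets the diagonal only at the origin, so it has dimension at most $n$. It contains a subset of dimension $\dim\cV+n-r$, and the claim follows.

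Now suppose that $C$ is not a cone and contains no rational line, but that $\dim\cV>r$. Let $h\in Z$ be a smooth point of $\cV$. Let $\cT$ be the tangent space to $\cV$ at $h$, and let $\cK=\ker M(h)$. Both spaces are rational, and $\dim\cT+\dim\cK\geq n+1$. The rank of $M$ is at most $r$ on $\cV$. Differentiating this condition at $h$ shows that, for $t\in\cT$, the matrix $M(t)$ maps $\cK$ into the image of $M(h)$. That image is $\cK^\perp$, so
\begin{equation}\label{tangent}
\tau(t,y,y')=0\qquad(t\in\cT,\ y,y'\in\cK).
\end{equation}
In particular $C$ vanishes on $\cT\cap\cK$. Since there is no rational line, this intersection is spanned by a single rational vector $v\neq0$, and $\cT+\cK$ is the whole space.

By \eqref{tangent}, the linear form $\tau(v,v,\cdot)$ vanishes on both $\cT$ and $\cK$. Hence $v$ is a singular point of $C$. A cubic form vanishes on the span of any two of its singular points, so $C$ has at most one rational singular point up to scaling. We may therefore take the same $v$ for every choice of $h$.

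It follows that $M(v)h=M(h)v=0$ for a dense set of $h\in\cV$. Thus $\cV$, and with it $\cT$, lies in the kernel of $M(v)$. The bilinear form $\tau(v,\cdot,\cdot)$ also vanishes on $\cK\times\cK$, by \eqref{tangent}. As $\cT+\cK$ is the whole space, we conclude that $M(v)=0$. So $C$ is a cone, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{MT1}: rational lines and cones}\label{degen}

Let $P$ be as in Theorem \ref{MT1}. If $C$ is not a cone and contains no rational line, we apply Theorem \ref{MT2} to a closed box on which $C>0$. For the remaining cases we need the following theorem, and a way of choosing fibres with no local obstruction.

\begin{proposition}[Iwaniec \cite{Iw}]\label{Iwaniec}
Let $g\in\bZ[x_1,x_2]$ be a quadratic polynomial whose coefficients have no common factor. Suppose that $g$ is irreducible over $\bQ$, that it takes arbitrarily large odd values, and that $\partial_1g$ and $\partial_2g$ are linearly independent. Then $g$ represents infinitely many primes.
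\end{proposition}

\begin{lemma}\label{fibre}
Split the variables as $(x,y)$, with $y\in\bZ^m$ and $m\geq2$. Suppose that $P$ has degree one or two in $x$. Then every non-empty open cone in $\bR^m$ contains a set of integer points $y_0$ of positive lower density for which $P(x,y_0)$ has no fixed prime divisor.
\end{lemma}

\begin{proof}
Let $\Omega_p$ be the set of $y$ modulo $p$ for which $P(x,y)\not\equiv0\pmod p$ for some $x$. It is non-empty for every $p$. For $p\geq3$, its complement is the common zero set of the coefficients $c_j(y)$ of $P$, regarded as a polynomial in $x$.

Since $P$ is irreducible, the $c_j$ have no common factor in $\bQ[y]$. So there are two integer linear combinations of them which are coprime in $\bQ[y]$. It follows that $\Omega_p$ has density $1-O(p^{-2})$, and the product of these densities is positive. By Ekedahl's sieve \cite{Ek}, \cite[\S3]{Po}, the set of $y$ at which two coprime polynomials have a common prime factor exceeding $z$ has upper density tending to $0$ as $z\to\infty$. The lemma now follows from the Chinese remainder theorem, applied to the primes up to a large $z$.
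\end{proof}

If $P$ has degree one in $x$, then Lemma \ref{fibre} supplies a non-constant linear fibre with no fixed prime divisor, and Dirichlet's theorem finishes the proof. We may exclude this possibility in both of the cases below.

\subsection{The cubic part contains a rational line}

After a unimodular substitution the line is $y=0$, where $x=(x_1,x_2)$ and $y\in\bZ^{n-2}$. Then $P$ has degree two in $x$. Its quadratic part in $x$ is a binary form $Q_y$ whose coefficients have degree at most one in $y$.

We claim that $\partial_1P$ and $\partial_2P$ are linearly independent over $\bQ(y)$. A relation $u_1\partial_1P+u_2\partial_2P=0$ would put $u$ in the radical of $Q_y$, so the discriminant of $Q_y$ would vanish identically. After homogenizing in $y$, we see that the linear span of the forms $Q_y$ would consist of singular forms. The singular binary quadratic forms make up a smooth conic, which contains no line, so this span would be one-dimensional. Then $u$ would be proportional to a constant vector, contrary to the non-degeneracy of $P$.

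By Gauss's lemma $P$ is irreducible over $\bQ(y)$. By the claim and Hilbert's irreducibility theorem in its quantitative form \cite{Co}, the fibre $P(x,y_0)$ is an irreducible quadratic polynomial with independent partial derivatives for all $y_0$ outside a set of density zero.

Suppose first that $Q_y$ is not a constant negative definite form. Then there is an open cone in which $Q_y$ fails to be negative definite for all large $y$. Indeed, if $Q_y$ is not constant, then $Q_y(v)$ is a non-constant linear polynomial in $y$ for some $v$. Choose a large $y_0$ in this cone by Lemma \ref{fibre}, avoiding the exceptional set above, and choose $x_0$ with $P(x_0,y_0)$ odd.

There is a non-zero integer vector $v$ such that either $Q_{y_0}(v)>0$ or $v$ lies in the radical of $Q_{y_0}$. In the second case the derivative of the fibre along $v$ is a non-zero constant. In both cases the odd numbers $P(x_0+2tv,y_0)$, for $t\in\bZ$, are unbounded above. Proposition \ref{Iwaniec} therefore applies.

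It remains to treat $Q_y=-Q$ with $Q$ constant and positive definite. Completing the square gives
\[P(x,y)=\Gamma(y)-Q(x-v(y)),\qquad\Gamma(y)=P(0,y)+Q(v(y)),\]
where $v\in\bQ[y]^2$ has degree at most two. If $v$ has degree two, then $\Gamma$ has degree four and a non-negative leading form. Otherwise $\Gamma$ has degree three. In either case the leading form of $\Gamma$ is positive at some integer vector $d$.

Take $y_0$ from Lemma \ref{fibre}. Replace $d$ by a positive multiple, so that $v(y_0+td)-v(y_0)\in\bZ[t]^2$. Then
\[F(t,x)=P\big(x+v(y_0+td)-v(y_0),\,y_0+td\big)=g(t)+P(x,y_0),\]
where $g\in\bZ[t]$ has degree $k\in\{3,4\}$ and leading coefficient $g_k>0$. The polynomial $F$ has no fixed prime divisor. It is absolutely irreducible, since it defines a smooth conic over $\bC(t)$ and its quadratic part in $x$ has constant coefficients.

We apply Lemma \ref{criterion} with exponents $(1/k,1/2,1/2)$, so that $\phi=g_kt^k-Q(x)$ and $V=X^{1+1/k}$. Take a non-negative product weight supported near $t=1$, $x=0$. Then $S=S_1S_2$, where $S_1$ is the sum over $t$ and $S_2$ is the sum over $x$. Bounding the number of representations by a definite binary form in terms of the divisor function, we get
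\[\int_0^1|S_2|^2\ll X(\log X)^3.\]
Weyl's inequality, in the form given in \cite[\S4]{GT}, and partial summation show the following. If $|S_1(\alpha)|\geq\rho X^{1/k}$ with $0<\rho<1/2$, then $\|qg_k\alpha\|\ll\rho^{-O(1)}/X$ for some positive integer $q\ll\rho^{-O(1)}$. Hence $|S_1|\ll X^{1/k}L^{-c}$ on $\fm$, for an absolute constant $c>0$. This gives \eqref{minor} for large $A$. So $F$, and therefore $P$, represents infinitely many positive primes.

\subsection{The cubic part is a cone with no rational line}

After a unimodular substitution,
\[P=bx^2+\ell(y)x+P_0(y),\qquad x\in\bZ,\ y\in\bZ^{n-1},\]
where $b\neq0$ is an integer, $\ell$ has degree at most one, and $C=C(y)$. The form $C(y)$ has no non-trivial rational zero, since such a zero and the vertex would span a rational line. By Proposition \ref{geom}, it satisfies \eqref{Dav} as a form in $n-1\geq5$ variables.

Choose $(x_0,y_0)$ with $P(x_0,y_0)$ coprime to $2b$, and let $\ell_1$ be the linear part of $\ell$. Then
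\[F(x,z)=P(x-\ell_1(z),\,y_0+2bz)=bx^2+\ell(y_0)x+P_1(z),\]
where $P_1$ has cubic part $(2b)^3C$. The substitution is invertible modulo each prime not dividing $2b$, and $F(x_0,0)$ is coprime to $2b$. So $F$ has no fixed prime divisor. It is absolutely irreducible, because its discriminant in $x$ has odd degree.

We apply Lemma \ref{criterion} with exponents $(1/2,1/3,\dots,1/3)$. Take the product of an admissible weight in $z$, on whose support $b^3C>0$, and a non-negative weight in $x$ supported close to $0$. Write $S=S_1S_2$, where $S_1$ is the sum over $x$. Lemma \ref{quad}(i) below, with $r=H=1$ and with $X^{1/2}$ in place of $B$, gives
\[|S_1(\alpha)|^2\ll R\Theta+\frac{X}{R\Theta}\qquad(\alpha\in\fa(R,\Theta)).\]
Applying the first bound of Proposition \ref{main} to $P_1$, we find that in the range \eqref{range}
\[\frac{X}{V^2}\int_{\fa(R,\Theta)}|S|^2\ll\frac{(R\Theta)^{3/2}}{X}+(R\Theta)^{-1/2}\ll X^{-1/10}+(R\Theta)^{-1/2}.\]
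Summing over powers of two with $R\Theta>L/4$ gives \eqref{minor} for large $A$. This completes the proof of Theorem \ref{MT1}, subject to Proposition \ref{main} and Lemma \ref{quad}.

\section{Mean square estimates: preliminary steps}\label{prelim}

From now on we assume the hypotheses of Proposition \ref{main}, we define $S$ by \eqref{Sdef}, and we take $B$ large. We may suppose that $\partial_1C\neq0$ on the ball supporting $w$. For $h\in\bZ^n$ put
\[T_h(\alpha)=\sum_{x\in\bZ^n}w\Big(\frac{x+h}{B}\Big)w\Big(\frac xB\Big)e\big(\alpha(P(x+h)-P(x))\big).\]
The first lemma is a version of Heath-Brown's averaged differencing \cite{HB2}.

\begin{lemma}\label{vdC}
Let $\ep>0$ and $1\leq H\leq B^{1/2}$. For a measurable set $\fa\subset\bR/\bZ$, let $\fa^+$ be the set of points within $B^{\ep-2}/H$ of $\fa$. Then
\[\int_\fa|S|^2\ll1+\frac{B^{n-1}}{H^{n-1}}\sum_{|h|\leq c_1H}\int_{\fa^+}|T_h|,\]
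where $c_1$ depends only on $P$ and $w$.
\end{lemma}

\begin{proof}
Let $\cH$ be the set of integer points of $[0,B)\times[0,H)^{n-1}$, and put $f(x)=w(x/B)e(\alpha P(x))$. We have $\#\cH\cdot S(\alpha)=\sum_x\sum_{h\in\cH}f(x+h)$, and only $O(B^n)$ values of $x$ contribute. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|S(\alpha)|^2\ll\frac{B^n}{(\#\cH)^2}\sum_hm(h)T_h(\alpha),
\end{equation}
where $m(h)\leq\#\cH$ counts the representations of $h$ as a difference of two elements of $\cH$. The sum on the right is non-negative.

Fix a non-negative Schwartz function $k$ of integral $1$ whose Fourier transform is supported in $[-1,1]$. Let $\psi$ be the convolution of $HB^2k(HB^2\,\cdot)$ with the indicator function of the $B^{\ep-2}/(2H)$-neighbourhood of $\fa$. Then $0\leq\psi\leq1$, we have $\psi\geq1/2$ on $\fa$, and $\psi$ is smaller than any fixed negative power of $B$ outside $\fa^+$. Its Fourier coefficients vanish at frequencies larger than $HB^2$ in absolute value.

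Multiply \eqref{CS} by $\psi$ and integrate. If $x/B$ and $(x+h)/B$ lie in the support of $w$, and $|h_i|<H$ for $i\geq2$, then the mean value theorem gives
\[|P(x+h)-P(x)|\geq cB^2|h_1|-O(B^2H)\]
for some $c>0$. Hence $\int\psi T_h=0$ unless $|h_1|\ll H$. The lemma follows, since $\#\cH\asymp BH^{n-1}$.
\end{proof}

The sums $T_h$ have quadratic phases, and the next lemma gives three bounds for such sums. Part (i) is the usual one. Parts (ii) and (iii) will provide the saving in the critical range.

\begin{lemma}\label{quad}
Let $r\geq1$, $B\geq2$ and $1\leq H\leq B$. Let $G$ be a symmetric $r\times r$ integer matrix with entries $O(H)$ and determinant $\Delta\neq0$. Put
\[N(\alpha)=\#\{z\in\bZ^r:\ |z|<B,\ \|\alpha Gz\|<1/B\}.\]
If $W$ is smooth, with support and derivatives bounded by $O(1)$, then uniformly for $\beta\in\bR^r$ we have
\begin{equation}\label{weyl}
\Big|\sum_{x\in\bZ^r}W(x/B)\,e\big(\tfrac12\alpha\,x^tGx+\beta\cdot x\big)\Big|^2\ll B^rN(\alpha).
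\end{equation}
Write $\alpha=a/q+\theta$ with $(a,q)=1$, and put $\lambda=q(1+|\theta|HB^2)$. Then:
\begin{enumerate}
\item[(i)] $N(\alpha)\ll(\lambda/B+HB/\lambda)^r$;
\item[(ii)] $N(\alpha)\ll(q,\Delta)^r(1+B/q)^r(1+\lambda/B)^r$;
\item[(iii)] if $B\leq R\leq\lambda_0\leq B^2$, $D\geq1$ and $\ep>0$, then
\[\frac1{R^2}\sum_{\substack{R\leq q<2R\\(q,\Delta)\leq D}}\ \sideset{}{^*}\sum_{a\bmod q}\ \max_{\theta:\,\lambda\leq\lambda_0}N(a/q+\theta)\ll B^\ep D^r\,\frac BR\Big(\frac{\lambda_0}{B}\Big)^r,\]
where an empty maximum is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding the square and applying Poisson summation, we bound the left side of \eqref{weyl} by a constant times
\[B^r\sum_{|z|\ll B}\ \prod_{i=1}^r\big(1+B\|\alpha(Gz)_i\|\big)^{-2}.\]
Divide the range of $z$ into $O(1)$ cubes of side $B/2$, and divide $(\bR/\bZ)^r$ into cubes of side $1/\lceil2B\rceil$. Taking differences shows that at most $N(\alpha)$ vectors $z$ in one cube of the first kind have $\alpha Gz$ in a given cube of the second kind. This proves \eqref{weyl}.

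(i) For $0<Z\leq1$, let $N_Z$ count the $z$ with $|z|<ZB$ and $\|\alpha Gz\|<Z/B$. As $G$ is symmetric, Davenport's shrinking lemma \cite[Lemma 12.6]{Da} gives $N(\alpha)\ll Z^{-r}N_Z$. Take $Z=c\min(1,B/\lambda)$ with $c>0$ small. For $z$ counted by $N_Z$ we have
\[\|aGz/q\|\leq Z/B+|\theta Gz|\ll\frac{Z\lambda}{qB}\leq\frac cq.\]
Therefore $Gz=qk$ for some $k\in\bZ^r$, and $|\theta Gz|=\|\alpha Gz\|<Z/B$. We now have $q|k|\ll HZB$ and $q|\theta||k|<Z/B$, which together give $|k|\ll ZHB/\lambda$. Since $k$ determines $z$,
\[N(\alpha)\ll Z^{-r}(1+ZHB/\lambda)^r\ll(1+\lambda/B+HB/\lambda)^r.\]
The term $1$ may be dropped, because the product of the other two terms is $H\geq1$.

(ii) Every $z$ counted by $N(\alpha)$ satisfies
\begin{equation}\label{cong}
aGz\equiv s\pmod q\quad\text{for some }s\in\bZ^r\text{ with }|s|\ll\lambda/B.
\end{equation}
If $Gz\equiv0\pmod q$, then $\Delta z\equiv0\pmod q$. So for each $s$ the solutions of \eqref{cong} lie in at most $(q,\Delta)^r$ classes modulo $q$. Each class contains $O((1+B/q)^r)$ vectors with $|z|<B$.

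(iii) We use \eqref{cong} with $\lambda_0$ in place of $\lambda$, a condition which no longer involves $\theta$. Since $q\geq B$, there are $O(D^r)$ vectors $z$ for each triple $(q,a,s)$. The term $s=0$ contributes $O(D^r)$ to the average. This is acceptable, as $\lambda_0\geq R\geq B$.

For $s\neq0$, fix an index $j$ such that $s^*=(\adj(G)s)_j\neq0$. Then \eqref{cong} implies
\[a\Delta z_j\equiv s^*\pmod q.\]
For each of the $O(B)$ values of $z_j$, this has at most $(q,s^*)$ solutions $a$. Hence only $O(B(q,s^*))$ numerators admit a solution $z$. Now $|s^*|\ll B^r$, so the divisor bound gives $\sum_{q<2R}(q,s^*)\ll RB^\ep$. Each non-zero $s$ therefore contributes $O(B^{1+\ep}D^r/R)$ to the average, and there are $O((\lambda_0/B)^r)$ of them.
\end{proof}

Let $0<|h|\leq c_1H$, and let $r\geq1$ be the rank of $M(h)$. Being symmetric, $M(h)$ has a non-singular principal $r\times r$ submatrix $G_h$. Let $\Delta_h$ be its determinant and $N_h$ the corresponding counting function. The quadratic part of $P(x+h)-P(x)$ is $\frac12x^tM(h)x$. Fixing the $n-r$ variables not indexed by $G_h$ and applying \eqref{weyl}, we obtain
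\begin{equation}\label{Th}
|T_h(\alpha)|\ll B^n\big(N_h(\alpha)/B^r\big)^{1/2}.
\end{equation}
In particular, Lemma \ref{quad}(i) gives
\begin{equation}\label{pointwise}
|T_h(\alpha)|\ll B^n\Big(\frac\lambda{B^2}+\frac H\lambda\Big)^{r/2}.
\end{equation}
This also holds for $h=0$, with $r=0$.

\section{Proof of Proposition \ref{main}: the main ranges}\label{large}

Put $\eta=1/100$, and let $\sigma>0$ be sufficiently small in terms of $n$. In an exponent $O(\sigma)$ the implied constant depends only on $n$. We apply Lemma \ref{vdC} with $\ep=\sigma/2$ and $\fa=\fa(R,\Theta)$. Write $J=J(R,\Theta)$ and
\[Y=R\Theta/B,\]
so that $Y\leq2B^{4/5}$ by \eqref{range}.

\subsection{Large $Y$}

Suppose that $Y^{3/2}\geq RB^\sigma$, and take $H=Y^{1/2}$. Then $1\leq H\ll B^{2/5}$ and $\Theta\geq B^{1+\sigma}/H$. It follows that every point of $\fa^+$ has the form $a/q+\theta$ with $q\asymp R$ and $|\theta|\asymp\Theta/X$. For such points
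\[\lambda\asymp R\Theta H/B=H^3,\qquad\frac\lambda{B^2}+\frac H\lambda\ll H^{-2}.\]
By \eqref{pointwise} and \eqref{Dav}, we have $\sum_{|h|\leq c_1H}|T_h|\ll B^n$ on $\fa^+$. The measure of $\fa^+$ is $O(R^2\Theta/X)$, so Lemma \ref{vdC} gives
\[J\ll B^{-1}+RYH^{1-n}=B^{-1}+RH^{3-n}.\]
Recall that $R\leq H^3B^{-\sigma}$. For $n\geq6$ we obtain $J\ll B^{-\sigma}$, and for $n=5$ we obtain $J\ll H\leq(R\Theta)^{1/2}$. Both bounds are satisfactory, since $R\Theta\ll B^2$.

\subsection{The critical range}\label{critical}

Suppose that
\[Y^{3/2}<RB^\sigma\quad\text{and}\quad R\geq B^\eta,\]
and take $H=R^{1/3}B^\sigma$. We have $\Theta/X=Y/(RB^2)<B^{5\sigma/3-2}/H$. So every point of $\fa^+$ has the form $a/q+\theta$ with $R\leq q<2R$ and $|\theta|\leq\theta_0$, where $\theta_0=B^{2\sigma-2}/H$. For such points
\[R\leq\lambda\leq\lambda_0,\qquad\text{where }\lambda_0=4RB^{2\sigma}.\]
Lemma \ref{vdC} now gives
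\begin{equation}\label{JE}
J\ll B^{-1}+R^2H^{-n}B^{2\sigma}\sum_{|h|\leq c_1H}E(h),
\end{equation}
where
\[E(h)=\frac1{R^2}\sum_{R\leq q<2R}\ \sideset{}{^*}\sum_{a\bmod q}\ \max_{|\theta|\leq\theta_0}\frac{|T_h(a/q+\theta)|}{B^n}.\]
Since $R^{5/3}\leq B^2$, we have $\lambda/B^2+H/\lambda\ll B^{4\sigma}H^{-2}$. If $M(h)$ has rank $r$, then \eqref{pointwise} becomes
\begin{equation}\label{crude}
|T_h(a/q+\theta)|\ll B^{n+2n\sigma}H^{-r}.
\end{equation}
For $n=5$ this is enough: by \eqref{Dav} and \eqref{JE}, we get $J\ll R^{1/3}B^{7\sigma}\ll R^{1/2}$.

For $n\geq6$ we shall prove that
\begin{equation}\label{Eh}
E(h)\ll H^{-r}.
\end{equation}
This is trivial for $h=0$, so let $r\geq1$. Put $D=B^{3n\sigma}$. By the divisor bound, only $O(RB^\sigma/D)$ of the moduli $q$ have $(q,\Delta_h)>D$. By \eqref{crude}, they contribute $O(H^{-r})$ to $E(h)$. For the other moduli we distinguish two cases.

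Suppose that $R\leq B^{11/10}$. Lemma \ref{quad}(ii) gives $N_h\ll B^{O(\sigma)}(B/R+R/B)^r$. By \eqref{Th}, the contribution to $E(h)$ is
\[\ll B^{O(\sigma)}\Big(\frac1R+\frac R{B^2}\Big)^{r/2}\ll B^{O(\sigma)}H^{-r}\Big(R^{-1/3}+\frac{R^{5/3}}{B^2}\Big)^{r/2}\ll B^{O(\sigma)-\eta/6}H^{-r}.\]

Suppose instead that $R>B^{11/10}$. We use \eqref{Th}, the Cauchy--Schwarz inequality in $(a,q)$, and Lemma \ref{quad}(iii) with $\ep=\sigma$. The contribution to $E(h)$ is
\[\ll B^{O(\sigma)}\Big(\frac BR\Big)^{1/2}\Big(\frac R{B^2}\Big)^{r/2}\ll B^{O(\sigma)-1/20}H^{-r},\]
because $R/B^2\leq R^{-2/3}$.

Thus \eqref{Eh} holds if $\sigma$ is small enough. By \eqref{Dav}, the sum in \eqref{JE} is $O(1)$. Hence
\[J\ll B^{-1}+R^2H^{-6}B^{2\sigma}\ll B^{-4\sigma},\]
which proves Proposition \ref{main} in this range.

\section{Proof of Proposition \ref{main}: small denominators}\label{small}

It remains to treat $Y^{3/2}<RB^\sigma$ with $R<B^\eta$. These conditions imply $Y<B^\eta$.

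We first record some estimates which hold whenever $R\leq B^{1/4}$. For $a/q+\theta\in\fa(R,\Theta)$, Poisson summation gives
\begin{equation}\label{poisson}
S(a/q+\theta)=B^n\sum_{c\in\bZ^n}\gamma(a,q;c)\,I(\theta;Bc/q),
\end{equation}
where
\[\gamma(a,q;c)=q^{-n}\sum_{b\bmod q}e\Big(\frac{aP(b)+b\cdot c}{q}\Big),\qquad I(\theta;v)=\int w(u)\,e\big(\theta P(Bu)-v\cdot u\big)\,du.\]
All derivatives of $\theta P(Bu)$ with respect to $u$ are $O(\Theta)$ on the support of $w$. If $c\neq0$ and $|c|\geq B^\eta Y$, then $B|c|/q\gg\max(B^\eta\Theta,B^{3/4}|c|)$. Repeated integration by parts shows that these terms contribute $O(1)$ to \eqref{poisson}.

We also have, uniformly in $v$,
\begin{equation}\label{stat}
I(\theta;v)\ll\Theta^{-n/2}.
\end{equation}
To see this, put $\phi_X(u)=X^{-1}P(Bu)$, which differs from $C(u)$ by a polynomial with coefficients $O(1/B)$. Since $w$ is admissible, we have $|\nabla\phi_X(u+t)-\nabla\phi_X(u)|\gg|t|$ when $u$ and $u+t$ lie in its support. All derivatives of $\phi_X(u+t)-\phi_X(u)$ in $u$ are $O(|t|)$. Squaring out and integrating by parts in $u$, we get
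\[|I(\theta;v)|^2\ll\int_{|t|\ll1}(1+X|\theta||t|)^{-n-1}\,dt\ll\Theta^{-n}.\]

\subsection{Large $\Theta$}

Suppose that $R,Y<B^\eta$ and $\Theta>B^{1/2}$. Only $O(B^{2n\eta})$ terms of \eqref{poisson} matter, so \eqref{stat} gives $S\ll B^{n+2n\eta-n/4}$. As $R^2\Theta=RYB\leq B^{1+2\eta}$, we have for $n\geq5$
\[J\ll B^{1+2\eta+4n\eta-n/2}\ll B^{-1}.\]

\subsection{Small $\Theta$}

If $R\leq B^{1/4}$ and $\Theta\leq B^{1/2}$, then $B^\eta Y<1$, and \eqref{poisson} reduces to
\begin{equation}\label{oneterm}
S(a/q+\theta)=B^n\gamma(a,q;0)I(\theta;0)+O(1).
\end{equation}
Together with \eqref{stat}, this gives
\begin{equation}\label{JG}
J(R,\Theta)\ll B^{-1}+\Theta^{1-n}\mathcal G(R),\qquad\mathcal G(R)=\sum_{R\leq q<2R}\ \sideset{}{^*}\sum_{a\bmod q}|\gamma(a,q;0)|^2.
\end{equation}
The quantity $\mathcal G(R)$ does not depend on $B$, so we are free to estimate it with a different value of $B$. We may assume that $R$ is large, and we take $B=R^4$ and $\Theta=1$.

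For a small constant $c>0$ we have $|I(\theta;0)|\gg1$ when $|\theta|\leq c/X$. The intervals $|\alpha-a/q|\leq c/X$ are disjoint and lie in $\fa(R,1)$. Hence \eqref{oneterm} gives $\mathcal G(R)\ll J(R,1)+R^{-4}$. These parameters belong to the range treated in Section \ref{critical}. Therefore
\[\mathcal G(R)\ll R^{1/2}\quad(n=5),\qquad\mathcal G(R)\ll R^{-16\sigma}\quad(n\geq6).\]
Inserting these bounds in \eqref{JG}, with the original value of $B$, completes the proof of Proposition \ref{main}, and hence of Theorems \ref{MT1} and \ref{MT2}.

\end{document}
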